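\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rJ}{\mathrm J}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
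\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Klim}{Klim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{psmatrix}{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}

\title{Weak Maa\ss-Siegel forms of degree $2$\\[.3em]
\large Principal parts and the Kohnen limit process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\noindent\textbf{Abstract:}
An elliptic weak Maa\ss\ form is determined by its principal part up to a form of moderate growth. We prove the corresponding structure theorem for real-analytic Siegel modular forms of degree~$2$ and at most exponential growth, for all weights, levels, and eigenvalues. Only finitely many Fourier-Jacobi terms of such a form grow exponentially. Their Kohnen limits are nearly holomorphic or nearly antiholomorphic Jacobi forms. The resulting principal parts determine the form up to an automorphic form, and all principal parts occur. We deduce exactly for which weights of $\Sp_2(\ZZ)$ the Koecher principle holds in this class.

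\smallskip\noindent
\textbf{Keywords:} weak Maa\ss\ forms, real-analytic Siegel modular forms, Kohnen limit process, Koecher principle.\qquad
\textbf{MSC Primary:} 11F46.\quad\textbf{MSC Secondary:} 11F30, 11F37, 11F50.\par}

\section*{Introduction}

Niebur~\cite{Nie} constructed modular eigenfunctions of the hyperbolic Laplace operator that grow exponentially at the cusp. Such weak Maa\ss\ forms now underlie the theories of singular theta lifts and of mock modular forms~\cite{BF}. Their structure can be read off from the Fourier expansion
\[
 a_0(y)+\sum_{m\ne0}\sqrt y\,\big(a_mK_s(2\pi|m|y)+b_mI_s(2\pi|m|y)\big)\,e(mx),
 \qquad e(x):=e^{2\pi ix}.
\]
Only finitely many $b_m$ are nonzero. They constitute the principal part, which determines the form up to one of moderate growth.

In higher rank, the Koecher principle~\cite{Koe} excludes holomorphic examples. Miatello and Wallach~\cite[p.~415]{MW} conjectured that there are no real-analytic examples either, and proved this for irreducible quotients of products of hyperbolic spaces. Miller and Trinh~\cite{MT} ruled out growing Whittaker coefficients for spherical eigenfunctions on $\SL_3(\ZZ)\backslash\SL_3(\RR)$ of at most exponential growth and generic eigenvalue. The harmonic weak Siegel Maa\ss\ forms of Westerholt-Raum~\cite{WR} have singularities in the Siegel upper half space. In the setting of moderate growth, Fourier-Jacobi expansions of non-holomorphic Siegel modular forms were studied by Hirano~\cite{Hir} and Narita~\cite{Nar}. Kohnen~\cite{Koh}, Bringmann, Raum, and Richter~\cite{BRR}, and Raum and Richter~\cite{RR} extracted Jacobi forms from the asymptotic behavior of \emph{decaying} Fourier-Jacobi terms. The proofs in~\cite{BRR,RR} use multiplicity one for Fourier coefficients. This is not available for general eigenfunctions, where the equations for a single Fourier coefficient have infinitely many independent solutions.

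The purpose of this paper is to determine all real-analytic Siegel modular forms of degree~$2$ that grow at most exponentially. We need some notation. Let $G=\Sp_2(\RR)\subset\GL_4(\RR)$, $\Gamma=\Sp_2(\ZZ)$, and $K\cong\mathrm U(2)$, and let $\fz$ be the center of the enveloping algebra. To cover all levels, we fix a unitary representation $\varrho$ of $\Gamma$ with finite image and with $\varrho(-1)=\pm1$. A \emph{weak Maa\ss-Siegel form} is a $K$-finite and $\fz$-finite function on~$G$ that transforms by~$\varrho$ and is $O(e^{A\tr Y})$ over Siegel's fundamental domain, for some~$A$. Here
\[
 Z=\begin{psmatrix}\tau&z\\z&\tau'\end{psmatrix},\qquad
 Y=\Im Z=\begin{psmatrix}y&v\\v&y'\end{psmatrix},\qquad t:=\det(Y)/y .
\]
We write $\cW$ for the space of these forms, and $\cA\subset\cW$ for the automorphic forms, that is, for those of moderate growth. Every $f\in\cW$ has a Fourier-Jacobi expansion $\sum_mf_m$.

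We call a $K$-finite and $\fz$-finite function of index $m>0$ \emph{elementary} if it is a finite sum of products of a function of~$t$, a function on~$K$, and a derivative of a holomorphic Jacobi form. For $m<0$ we take complex conjugates. Elementary functions are governed by ordinary differential equations. Let $\cP_m$ be the space of elementary functions of index~$m$ modulo those that decay exponentially as $t\to\infty$ (see Definition~\ref{def:terms}).

\begin{maintheorem}[Principal parts]\label{thm:main}
Let $f\in\cW$ and $m\ne0$. Then $f_m$ is the sum of an elementary function $p_m$ and an exponentially decaying function, and one can take $p_m=0$ for almost all~$m$. The map $f\mapsto(p_m)_m$ yields an exact sequence of $(\fg,K)$-modules
\[
 0\longrightarrow\cA\longrightarrow\cW\longrightarrow\bigoplus_{m\ne0}\cP_m\longrightarrow0 .
\]
\end{maintheorem}

The spaces $\cP_m$ are described by a Kohnen limit process for \emph{growing} terms. Let $\rJ_{k,m}$ be the space of holomorphic Jacobi forms of weight~$k$, index~$m$, and type~$\varrho$.

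\begin{maintheorem}[The Kohnen limit process]\label{thm:limit}
Let $m>0$.
\begin{enumerate}
\item Let $\lambda\in\CC$, and let $k_1\ge k_2$ be integers with $(-1)^{k_1+k_2}=\varrho(-1)$. The $K$-type of highest weight $(k_1,k_2)$ occurs in the $\lambda$-eigenspace of the Casimir operator on $\cP_m$ with multiplicity
\[
 \sum_{k=k_2}^{k_1}\ \sum_{j\ge0}\big(\lfloor j/2\rfloor+1\big)\dim\rJ_{k-j,m}.
\]
\item Let $\widetilde\phi_m(Z)$ be the $m$-th Fourier-Jacobi term of a weak Maa\ss-Siegel form of scalar weight~$k$ that is an eigenfunction of~$\fz$. If $\widetilde\phi_m$ does not decay, then there are $j\ge0$ and $0\ne\phi\in\rJ_{k-j,m}$ with
\[
 \lim_{y'\to\infty}t^{k-j-1}e^{-4\pi mt}\,e(-m\tau')\,\widetilde\phi_m(Z)
 =\big(\partial_z+4\pi im\,v/y\big)^j\phi(\tau,z).
\]
\end{enumerate}
\end{maintheorem}

\begin{maincorollary}[The Koecher principle]\label{cor:koecher}\leavevmode
\begin{enumerate}
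\item Weak Maa\ss-Siegel forms of weight~$0$ have moderate growth, for all levels and all eigenvalues.
\item Let $\varrho$ be trivial and $k_1+k_2$ even. All weak Maa\ss-Siegel forms of $K$-type $(k_1,k_2)$ have moderate growth if and only if $-1\le k_2\le k_1\le1$.
\item The space of skew-harmonic Maa\ss-Siegel forms of~\cite{RR} does not change if exponential growth is permitted.
\end{enumerate}
\end{maincorollary}

\begin{remarks}
(1) The simplest elementary functions of weight~$k$ are
\[
 \phi(\tau,z)\,e(m\tau')\,e^{2\pi mt}\,t^{\frac{1-k}2}M_{\frac{k-1}2,s}(4\pi mt),\qquad\phi\in\rJ_{k,m},
\]
since~\eqref{eq:laplace} below reduces to Whittaker's equation for them. If $\phi$ is cuspidal and $\Re s>1$, their Poincar\'e series converge by comparison with an Epstein zeta function. So it is not hard to see that the conjecture of Miatello and Wallach cannot hold for all $K$-types. The main content of Theorem~\ref{thm:main} is the converse: holomorphic Jacobi forms account for all exponential growth. Maa\ss-Jacobi forms, skew-holomorphic Jacobi forms, and weakly holomorphic Jacobi forms contribute nothing further, and neither does the index~$0$.

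(2) We treat neither higher degree nor functions of more than exponential growth.
\end{remarks}

The proof has three key points. The first is a commutator identity for Maa\ss's determinant operators (Lemma~\ref{la:commutator}), modeled on the inequality of Tr\`eves~\cite{Tre}. We combine it with weighted estimates in the style of Agmon~\cite{Agm} and Froese--Herbst~\cite{FH} to show that $f_m$ can grow only at the rate $e^{2\pi|m|t}$. This takes the place of multiplicity one. The second is that the quartic Casimir operator increases the growth of $f_m$ by $t^2$, and applies a Cauchy-Riemann operator to its Kohnen limit. Since $f_m$ is $\fz$-finite, the limit must be nearly holomorphic. The third is a convexity argument that compares different cusps. It shows that Kohnen limits have no poles, and it is the main step in proving that the principal parts control~$f$.

Sections~\ref{sec:siegel} and~\ref{sec:jacobi} set up Siegel modular forms and Jacobi forms. Section~\ref{sec:estimates} contains the weighted estimates. We treat the indices $m\ne0$ in Section~\ref{sec:nonzero} and the index $m=0$ in Section~\ref{sec:zero}. The main results are proved in Section~\ref{sec:global}.

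\section{Maa\ss-Siegel forms of degree $2$}\label{sec:siegel}

\subsection{Preliminaries}

We view $Z$, $Y$, $\tau$, $y$, $t$, and $\alpha:=v/y$ as functions on $G$ via $Z=g(i1_2)$. Lie algebras are complexified and act by right differentiation. The Jacobi group $G^\rJ$ is the stabilizer of the row vector $(0,0,0,1)$. It is the semidirect product of $\SL_2(\RR)$ and a Heisenberg group, and $G^\rJ\cap K=\SO_2(\RR)$. Put $\Gamma^\rJ=\Gamma\cap G^\rJ$. We have $G=G^\rJ\{a_t\}K$ with $a_t=\diag(1,t^{1/2},1,t^{-1/2})$.

Fix a smooth $\SL_2(\ZZ)$-invariant function $h(\tau)\ge1$ with $h=y$ for $y\ge2$. Let $\hgt(g)=\max|xg|^{-2}$, where $0\ne x\in\ZZ^4$. Then $\sqrt{th}\ll\hgt$, and $\hgt\ll t+h$ if $t$ is bounded below. On the set
\[
 \fS=\{g\in G: y\ge\tfrac14,\ t\ge\tfrac12y\}
\]
we have $\hgt\asymp t$ and $h\asymp y$. It contains all $g$ with Minkowski reduced $Y$ and $y\ge\frac14$, and $\Gamma\fS=G$. The positive constants $A$, $C$, and $c$ may change from line to line.

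\begin{definition}
A smooth function $f:G\to V(\varrho)$ belongs to $\cW$ if
(i)~$f(\gamma g)=\varrho(\gamma)f(g)$ for all $\gamma\in\Gamma$,
(ii)~$f$ is $K$-finite and $\fz$-finite, and
(iii)~$f=O(e^{A\hgt})$ for some~$A$.
It belongs to $\cA$ if, in addition, $f=O(\hgt^A)$ for some~$A$.
\end{definition}

A $K$-finite and $\fz$-finite function equals its convolution with a test function of arbitrarily small support~\cite[Theorem~1]{HC}. Hence all its derivatives at~$g$ are bounded by its $L^2$-norm on a fixed neighborhood $g\mathcal O$. We use this without further comment.

We write $f_T$ for the Fourier terms of $f$, where $T=\begin{psmatrix}n&r/2\\r/2&m\end{psmatrix}$ is rational of bounded denominator, and $f_m$ for its Fourier-Jacobi terms. A function has index~$m$ if the translation $\tau'\mapsto\tau'+s$ multiplies it by $e(ms)$. Throughout,
\[
 \mu:=2\pi m .
\]

\begin{lemma}\label{la:large-index}
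For $f\in\cW$ we have $|f_m(g)|\le Ce^{-c|m|t}\sup_{g\mathcal O}|f|$, uniformly in $m$ and $g$.
\end{lemma}
\begin{proof}
A basis of the space generated by $f$ under $K$ and $\fz$ satisfies a left invariant elliptic system with analytic coefficients. By interior analytic estimates, its derivatives of order~$l$ at $g$ are at most $C^{l+1}l!\sup_{g\mathcal O}|f|$. On $G^\rJ a_t$, the operator $t\,\partial/\partial\Re(\tau')$ is given by a fixed element of~$\fg$. Integrate by parts $l$ times and optimize~$l$.
\end{proof}

\subsection{Differential operators}

We have $\fg=\fp^+\oplus\fk\oplus\fp^-$, where $\fp^\pm$ consists of the matrices $E^\pm(S)=\frac12\begin{psmatrix}S&\pm iS\\\pm iS&-S\end{psmatrix}$ with symmetric~$S$. In terms of the matrix units $e_{ij}$, set
\begin{gather*}
 X_\pm=E^\pm(e_{11}),\qquad B_\pm=\tfrac12E^\pm(e_{12}+e_{21}),\qquad A_\pm=E^\pm(e_{22}),\\
 Y_\pm=\tfrac12\begin{psmatrix}e_{21}&\pm i(e_{12}+e_{21})\\0&-e_{12}\end{psmatrix},\qquad
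 \kappa_1=[X_+,X_-],\qquad\kappa_2=[A_+,A_-].
\end{gather*}
The elements $\kappa_1,\kappa_2\in\fk$ measure weights, and $X_\pm$, $Y_\pm$, $\kappa_1$ lie in the Lie algebra $\fg^\rJ$ of~$G^\rJ$. On functions on $G^\rJ$ of index~$m$, we have
\begin{equation}\label{eq:relations}
 [Y_+,Y_-]=\mu,\qquad[X_\pm,Y_\pm]=0,\qquad[X_\pm,Y_\mp]=-Y_\pm .
\end{equation}
The operator $H=-\frac12(Y_+Y_-+Y_-Y_+)$ acts along the compact Heisenberg fibers of $\Gamma^\rJ\backslash G^\rJ$. If $m\ne0$, its eigenvalues are $|\mu|(j+\frac12)$ with integers $j\ge0$.

Maa\ss's operators $N_\pm=A_\pm X_\pm-B_\pm^2$ transform under $K$ by $\det^{\pm2}$. The algebra $\fz$ has generators $\Omega_2$ and $\Omega_4$ that correspond to the trace form and to the determinant. They are invariant under the center of~$K$, so the Poincar\'e-Birkhoff-Witt theorem gives, after scaling,
\begin{equation}\label{eq:casimir}
 \Omega_2\in A_+A_-+2B_+B_-+X_+X_-+U(\fk),\qquad
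 \Omega_4\in N_+N_-+\fp^+\fp^-U(\fk)+U(\fk).
\end{equation}

A \emph{column} is a finite tuple $F$ of smooth functions on $G$ with $F(gk)=\pi(k)^{-1}F(g)$ for a unitary representation $\pi$ of~$K$. Then $U(\fk)$ acts on $F$ by constant matrices. We write $\lin(\cdots)$ for a linear combination with constant matrix coefficients. We say that $F$ is \emph{$\Omega_2$-closed} if $\Omega_2F=\lin(F)$, and \emph{closed} if also $\Omega_4F=\lin(F)$. Every $K$-finite and $\fz$-finite function is an entry of a closed column. Applying a basis of a finite dimensional $K$-stable space $\mathfrak u\subset U(\fg)$ to $F$ yields a column~$\mathfrak uF$, which inherits either property.

We identify $F$ with the function $(g,t)\mapsto F(ga_t)$ on $G^\rJ\times\RR_{>0}$. From now on $X_\pm$ and $Y_\pm$ act on the variable in~$G^\rJ$. Thus the element $Y_\pm$ of $\fg$ acts as $t^{1/2}Y_\pm$. Put
\[
 P_\pm=(\partial_t\mp\mu)X_\pm-Y_\pm^2,\qquad
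 \cL=\partial_t^2-\mu^2-2t^{-1}H+t^{-2}X_+X_- .
\]

\begin{lemma}
A column $F$ of index $m$ satisfies
\begin{gather}
 A_\pm F=t(\partial_t\mp\mu)F\pm\tfrac12\kappa_2F,\qquad B_\pm F=t^{1/2}Y_\pm F+\lin(F),\label{eq:AB}\\
 t^{-1}N_\pm F=P_\pm F+\lin\big(t^{-1}X_\pm F,\ t^{-1/2}Y_\pm F,\ t^{-1}F\big).\label{eq:N}
\end{gather}
The equation $\Omega_2F=\lin(F)$ takes the form
\begin{equation}\label{eq:laplace}
 \cL F=t^{-1}(\partial_t-\mu\kappa_2)F+\lin\big(t^{-3/2}Y_+F,\ t^{-3/2}Y_-F,\ t^{-2}F\big).
\end{equation}
The matrices in $\lin$ do not depend on $m$.
\end{lemma}
\begin{proof}
Equation~\eqref{eq:AB} is the Iwasawa decomposition. In $\fg$ we have $B_\pm-Y_\pm\in\fk$, $[B_\pm-Y_\pm,B_\pm]=\frac12X_\pm$, and $[B_+-Y_+,B_-]=-\frac12A_-$. Insert this into $N_\pm$ and into~\eqref{eq:casimir}.
\end{proof}

\section{Jacobi forms}\label{sec:jacobi}

\subsection{Nearly holomorphic Jacobi forms}

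Let $m>0$. Consider the $\SO_2(\RR)$-finite functions on $G^\rJ$ of index~$m$ that transform by $\varrho$ under~$\Gamma^\rJ$, and each of whose derivatives is $O(e^{Ah})$ for some~$A$. Let $\cN^!_m$ be the space of those that are annihilated by a power of $X_-$ and by a power of~$Y_-$. It is a $\fg^\rJ$-module. Its finitely generated submodules have finite dimensional weight spaces, and their weights are bounded below. By~\eqref{eq:relations}, $Y_+$ is injective wherever $Y_-$ is locally nilpotent.

In classical terms (see~\cite{BS}), $X_-$ and $Y_-$ are the Cauchy-Riemann operators, $Y_+$ is a multiple of $\partial_z+4\pi imv/y$, and elements of $\cN^!_m$ are polynomials in $1/y$ and $\alpha$ with holomorphic coefficients. On elements of $G^\rJ$ with upper triangular image in $\SL_2(\RR)$, the Fourier term of index~$T$ therefore equals
\begin{equation}\label{eq:jacobi-term}
 q(y^{\pm1/2},\alpha)\,e^{-2\pi(n_0y+my(\alpha-\alpha_0)^2)}\,e(\tr T\Re Z),
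 \qquad n_0=\frac{\det T}m,\quad\alpha_0=-\frac r{2m},
\end{equation}
for a polynomial $q$. Let $\cN_m\subset\cN^!_m$ be the submodule in which only $T\ge0$ occur.

\begin{lemma}\label{la:nearly}
Put $D=2\mu X_--Y_-^2$ and $R=2\mu X_++Y_+^2$. The weight~$k$ part of $\cN_m$ is $\bigoplus_{i,j\ge0}R^iY_+^j\,\rJ_{k-2i-j,m}$, and $R^iY_+^j$ is injective on each summand. All weights of $\cN_m$ are positive. The elements of a finitely generated submodule of $\cN_m$ are $O(h^A)$ for a common~$A$.
\end{lemma}
\begin{proof}
By~\eqref{eq:relations}, $D$ and $R$ commute with $Y_\pm$, and $\cN_m=\bigoplus_jY_+^j\ker(Y_-)$. The theta decomposition~\cite[\S5]{EZ} identifies $\ker(Y_-)$ with a space of nearly holomorphic elliptic modular forms of half-integral weight. On it, $D$ and $R$ are multiples of the lowering and raising operators. Since the weight is not an integer, $D^iR^i\phi$ is a nonzero multiple of $\phi$ for holomorphic~$\phi$. The decomposition follows by induction on the depth. The remaining claims hold because elliptic modular forms have nonnegative weight, and because they and theta functions have uniformly moderate growth.
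\end{proof}

For $m<0$ we define $\cN^!_m$ and $\cN_m$ by complex conjugation. Conjugation replaces $m$ by $-m$ and $\varrho$ by $\overline\varrho$, and it interchanges the subscripts~$\pm$.

\subsection{Abstract Fourier-Jacobi terms}

The next definition adapts the abstract Fourier-Jacobi terms of~\cite{RR}.

\begin{definition}\label{def:terms}
Let $\cW_m$ be the space of $K$-finite and $\fz$-finite functions on $G$ of index~$m$ that transform by $\varrho$ under $\pm\Gamma^\rJ$ and that, on each region $t\ge t_0>0$, are $O(e^{A(t+h)})$ for some~$A$. Such a function \emph{decays} if it is $O(e^{-ct+Ah})$ for $t\ge1$ and some $c,A>0$.

For $m\ne0$, let $\cE^!_m$ consist of those $p\in\cW_m$ for which all functions $g\mapsto p(ga_tk)$ on $G^\rJ$ lie in one finite dimensional subspace of~$\cN^!_m$. Define the space $\cE_m$ of \emph{elementary} functions in the same way, using~$\cN_m$. Let $\cP_m$ be the quotient of $\cE_m$ by its decaying elements.
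\end{definition}

These spaces are $(\fg,K)$-modules, and $f_m\in\cW_m$ for $f\in\cW$.

\section{Weighted estimates}\label{sec:estimates}

\subsection{A commutator identity}

Let $\Lambda$ be a subgroup of $\Gamma^\rJ$, let $\psi(\tau)$ be real and $\Lambda$-invariant, and let $\chi(t)$ be real. We use the norm
\[
 \|u\|^2=\int\|u(\cdot,t)\|_\psi^2\,e^{-2\chi(t)}\,dt,\qquad
 \|u(\cdot,t)\|_\psi^2=\int_{\Lambda\backslash G^\rJ}|u(g,t)|^2e^{-2\psi}\,dg,
\]
and the corresponding inner product and adjoints. Let $\Delta$ be the hyperbolic Laplace operator in~$\tau$, with $\Delta\log y=-1$. For $b=\partial_t+\mu$, we have
\[
 b^*=-\partial_t+\mu+2\chi',\qquad Y_-^*=-Y_+,\qquad X_-^*=-X_++2(X_+\psi),\qquad
 \omega:=[X_-,X_-^*]=\kappa_1+2\Delta\psi .
\]
We state the following identities for compactly supported $u$ of index~$m$. By approximation, they also hold for the functions to which we apply them. We have
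\begin{equation}\label{eq:coercive}
 \Re\big((\partial_t\pm\mu)u,u\big)=\big((\chi'\pm\mu)u,u\big),\qquad
 2(Hu,u)=\|Y_+u\|^2+\|Y_-u\|^2\ge|\mu|\,\|u\|^2 .
\end{equation}

\begin{lemma}\label{la:commutator}
We have
\[
 \|P_-u\|^2=\|P_-^*u\|^2+4(\chi'Hu,u)-2(\chi''X_-u,X_-u)-(\omega b^*u,b^*u).
\]
The same holds for $P_+$, with $X_-$, $\mu$, $\kappa_1$ replaced by $X_+$, $-\mu$, $-\kappa_1$.
\end{lemma}
\begin{proof}
From~\eqref{eq:relations} we find that $[X_-^*,Y_-^2]=[Y_-^{*2},X_-]=-2H$ and $[Y_-^{*2},Y_-^2]=-4\mu H$. Moreover, $b+b^*=2(\mu+\chi')$ and $[b,b^*]=2\chi''$. Hence
\[
 [P_-^*,P_-]=[b^*X_-^*,bX_-]+2(b+b^*)H-4\mu H=-2\chi''X_-^*X_--\omega bb^*+4\chi'H.\qedhere
\]
\end{proof}

\subsection{Rates of growth}

In this section and in Section~\ref{sec:nonzero}, we integrate over $t\ge1$ and take $\Lambda=\Gamma^\rJ$ and $\psi=\sigma h$ with $\sigma>0$. We also allow one variant, needed in Section~\ref{ssec:poles}, in which $\Lambda$ is the group of integral translations of~$Z$, all functions are supported in $y\ge1$, and $h$ is replaced by~$y$.

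A column $F$ of index $m$ is \emph{tame} for $\sigma$ if it satisfies two conditions.
\begin{enumerate}
\item[(i)] For all $u\in U(\fg)$ and $l\ge0$, the norm $\|h^luF(\cdot,t)\|_\psi$ is locally bounded, and for some $L$ the contribution of $\{h\ge Lt\}$ to it is $O(t^A)$.
\item[(ii)] $F$ is closed up to error terms, each of whose derivatives has $\psi$-norm $O(t^A)$.
\end{enumerate}
Closed columns with entries in $\cW_m$ are tame for large~$\sigma$. The \emph{rate} $\rho(F,\sigma)$ is the infimum of all $\rho$ such that $\|F\|<\infty$ for $\chi=\rho t$.

We will let $\chi$ run through a family for which $\chi(1)$ is bounded, $\chi'$ lies between two positive constants, and $\|t^aF\|<\infty$ for all~$a$. We write
\[
 u\preceq v\qquad\text{if}\qquad\|u\|\le C\|v\|+C'.
\]
Here $C'$ is bounded along the family, and $C$ depends on the family only through the bounds for $\chi'$ at large~$t$. Before integrating by parts we always multiply by a cutoff $\eta(t)$ that vanishes for $t\le t_0$. This affects only~$C'$, as do the terms in (i) and~(ii). Put
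\[
 \cD=\{\partial_t,\ t^{-1/2}Y_\pm,\ t^{-1}X_\pm\}.
\]

\begin{lemma}\label{la:elliptic}
Let $F$ be tame. Then $QF\preceq F$ for every product $Q$ of elements of~$\cD$. If $v$ is an entry of $\fg F$, then $\cD v\preceq(v,F)$. Both estimates persist if the two sides are multiplied by a power of~$t$.
\end{lemma}
\begin{proof}
Let $w=\eta e^{-\chi-\psi}$. Integration by parts, with unweighted measure, gives
\begin{multline}\label{eq:agmon}
 \int|\partial_t(wv)|^2+t^{-1}\big(|Y_+(wv)|^2+|Y_-(wv)|^2\big)+t^{-2}|X_-(wv)|^2\\
 =\int\big(|\partial_tw|^2+t^{-2}|X_-w|^2-\mu^2w^2\big)|v|^2-\Re\int w^2\,\cL v\cdot\overline v .
\end{multline}
We first let $\eta$ have compact support and then pass to the limit. Since $X_-\psi\ll h$, tameness bounds the first integral on the right by $C\|v\|^2+C'$. The relation $[X_+,X_-]=\kappa_1$ controls $X_+$ in terms of~$X_-$. For $v=F$, the last integral is absorbed by means of~\eqref{eq:laplace}. Thus $\cD F\preceq F$. Powers of $t$ can be included in~$\chi$. By~\eqref{eq:AB}, we obtain $t^{-1}\fg F\preceq F$, and the first claim follows by induction. If $v$ is an entry of $\fg F$, then~\eqref{eq:laplace} for the column $\fg F$ shows that $\cL v\preceq t^{-1}\fg F\preceq F$. This gives the second claim.
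\end{proof}

\begin{proposition}\label{prop:rate}
If $F$ is tame for $\sigma$ and $0<\rho(F,\sigma)<\infty$, then $\rho(F,\sigma)=|\mu|$.
\end{proposition}
\begin{proof}
Suppose that $\rho:=\rho(F,\sigma)\ne|\mu|$, and fix a small $\eps>0$. For large $r$, choose $\chi$ with
\[
 \chi(1)=0,\qquad\chi'=\rho-\eps\ \text{ on }[1,r],\qquad\chi'=\rho+\eps\ \text{ on }[2r,\infty),\qquad0\le\chi''\le C\eps/t .
\]
Set $F'=t^{-1}N_-F$ and $U=(F,F')$. Then $\|U\|$ is finite and tends to infinity with~$r$. Call $u$ \emph{small} if $\|u\|\le\delta(\eps)\|U\|+C'$, where $\delta(\eps)\to0$ as $\eps\to0$ and $C'$ is independent of~$r$. For instance, $t^{-1/2}U$ is small. We reach a contradiction by showing that $U$ is small.

By~\eqref{eq:casimir}, we have $t^{-2}N_+N_-F\preceq F$. Hence~\eqref{eq:N} and Lemma~\ref{la:elliptic} give
\[
 P_-(t^{-1/2}F)\preceq t^{-1/2}U,\qquad P_+(t^{-1/2}F')\preceq t^{-1/2}U .
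\]
Apply Lemma~\ref{la:commutator} to these two expressions. The terms containing $\omega$ are at most $C\|t^{-1/2}U\|^2+C'$, and those containing $\chi''$ are at most $C\eps\|t^{-1}X_\pm U\|^2$. So $t^{-1/2}Y_\pm U$ is small.

If $Q$ is a product of elements of $\cD$ and $QU$ is small, then so is $Q_1QU$ for $Q_1\in\cD$. Indeed, $\|Q_1QU\|^2=(QU,Q_1^*Q_1QU)$, and $Q_1^*Q_1QU\preceq U$ by tameness and Lemma~\ref{la:elliptic}. In particular, $t^{-1}Y_\pm^2U$ and $t^{-1}HU$ are small. By the definition of $P_\pm$, so are
\[
 (\partial_t+\mu)\,t^{-1}X_-F\qquad\text{and}\qquad(\partial_t-\mu)\,t^{-1}X_+F'.
\]
The functions $\chi'\pm\mu$ are bounded away from zero. Thus~\eqref{eq:coercive} shows that $t^{-1}X_-F$ and $t^{-1}X_+F'$ are small, and hence that $t^{-2}X_+X_-U$ is small. Equation~\eqref{eq:laplace} now implies that $(\partial_t-\mu)(\partial_t+\mu)U$ is small. Two more applications of~\eqref{eq:coercive} finish the proof.
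\end{proof}

\begin{lemma}\label{la:convex}
Suppose that $F$ is tame and $\rho(F,\sigma)\le C/(\sigma-\sigma_0)$ for all $\sigma>\sigma_0\ge0$. Then $\rho(F,\sigma)\le0$ for all $\sigma>\sigma_0$.
\end{lemma}
\begin{proof}
By H\"older's inequality, $\max(\rho(F,\sigma),0)$ is convex in $\sigma$, and so it is continuous. It takes values in $\{0,|\mu|\}$ and tends to $0$ as $\sigma\to\infty$.
\end{proof}

\section{The Kohnen limit process for $m\ne0$}\label{sec:nonzero}

By complex conjugation, it suffices to treat $m>0$. All columns in this section have entries in~$\cW_m$.

\subsection{Polynomial bounds}

\begin{proposition}\label{prop:polynomial}
For every column $F$ there is $J$ such that, for each $W\in U(\fg^\rJ)$, we have $WF=O(t^Je^{\mu t+Ah})$ for $t\ge1$ and some~$A$.
\end{proposition}
\begin{proof}
We may assume that $F$ is closed. Choose $\sigma$ such that $F$ is tame and has finite rate for $\sigma-1$. By Proposition~\ref{prop:rate}, that rate is at most~$\mu$. We use the weights
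\[
 \chi=(\mu+\eps)t+J\log t,\qquad J\ge0,\quad\eps\to0 .
\]
They are concave, so we can drop the term containing $\chi''$ in Lemma~\ref{la:commutator}. The constant $C$ in $\preceq$ is independent of~$J$.

\emph{Step 1: The column $F'=t^{-1}N_-F$.} Let $\delta>0$. The region $h\ge\delta t$ makes a bounded contribution to~\eqref{eq:agmon}, because the rate for $\sigma-1$ is at most~$\mu$. Outside this region, $\chi'^2-\mu^2+t^{-2}|X_-\psi|^2\ll\delta^2$ for small $\eps$ and large~$t$. Therefore
\[
 (\partial_t-\mu)F,\quad t^{-1/2}Y_\pm F,\quad t^{-1}X_\pm F\ \preceq\ \delta F,
\]
with $C$ independent of $\delta$. The same holds for~$F'$. By~\eqref{eq:casimir} and~\eqref{eq:N}, we obtain $P_+F'\preceq(F,\delta F')$. We also have $(\partial_t-\mu)^*F'\preceq\delta F'$. For small $\delta$, Lemma~\ref{la:commutator} and~\eqref{eq:coercive} yield
\begin{equation}\label{eq:Fprime}
 F',\ Y_\pm F'\ \preceq\ F .
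\end{equation}

\emph{Step 2: The bound for $F$.} By~\eqref{eq:N} and~\eqref{eq:Fprime}, we have $P_-F\preceq F$. Lemma~\ref{la:commutator} gives $Y_\pm F\preceq F$, and then Lemma~\ref{la:elliptic} gives $\cD Y_\pm F\preceq F$. Since $[P_-,Y_-]=0$ and $[P_-,Y_+]=(2\mu-b)Y_-$, it follows from~\eqref{eq:N} and~\eqref{eq:Fprime} that $P_-Y_\pm F\preceq F$. Another application of Lemma~\ref{la:commutator} shows that $HF,\ Y_-^2F\preceq F$. Now $bX_-=P_-+Y_-^2$ and~\eqref{eq:coercive} give $X_-F\preceq F$, and Lemma~\ref{la:elliptic} gives $t^{-1}X_+X_-F\preceq F$. Inserting these bounds into~\eqref{eq:laplace}, we find that
\[
 t(\partial_t-\mu)(\partial_t+\mu)F\preceq F .
\]
On the other hand, $\Re(t(\partial_t-\mu)u,u)\ge(J-\frac12)\|u\|^2$ and $\|(\partial_t+\mu)u\|\ge2\mu\|u\|$. Thus $(J-\frac12)F\preceq F$. For large $J$, which we now fix, $\|F\|$ remains bounded as $\eps\to0$.

\emph{Step 3: Derivatives.} Consider linear combinations $v$ of entries of $t^auF$, where $a\in\RR$ and $u\in U(\fg)$. Let $J_n(v)$ be the infimum of all $J'$ with the following property: for $\chi=\mu t+J'\log t$ and some~$\sigma$, we have $\|Qv\|<\infty$ for all products $Q$ of at most $n$ elements of~$\cD$. This sequence is nondecreasing. It is bounded above by Step~2 and Lemma~\ref{la:elliptic}, and integration by parts gives $2J_n\le J_{n-1}+J_{n+1}$. So it is constant. Hence the space $\cB=\{v:J_0(v)\le J\}$ is stable under~$\cD$.

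By~\eqref{eq:Fprime}, all $F_i=t^{-i}N_-^iF$ have entries in $\cB$. Give $\kappa_1$, $Y_\pm$, and $X_\pm$ the degrees $0$, $1$, and~$2$. We show by induction on the degree that $WF_i\in\cB$ for all $i$ and all words $W$ in these operators. Assume this up to degree~$n$, and let $W$ have degree at most~$n$. By~\eqref{eq:relations}, the commutators $[X_-,W]$, $[Y_-,W]$, and $[Y_-^2,W]$ have degree at most~$n$. Since
\[
 P_-F_i=F_{i+1}+\lin\big(t^{-1}X_-F_i,\ t^{-1/2}Y_-F_i,\ t^{-1}F_i\big)
\]
and $\cD\cB\subset\cB$, we find that $P_-WF_i\in\cB$. Lemma~\ref{la:commutator}, with $\eps\to0$, shows that $Y_\pm WF_i\in\cB$. If $W$ has degree at most $n-1$, then $bX_-WF_i=(P_-+Y_-^2)WF_i\in\cB$, and so $X_-WF_i\in\cB$ by~\eqref{eq:coercive}. Finally, $X_+WF_i\in\cB$, because $\|X_-^*v\|^2=\|X_-v\|^2+(\omega v,v)$ and $X_+=-X_-^*+O(h)$. This completes the induction.

Sobolev's inequality, applied to $WF,\partial_tWF\in\cB$, proves the claim with $J+1$ in place of~$J$.
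\end{proof}

The \emph{order} of $F$ is the infimum of all $a$ such that $F=O(t^ae^{\mu t+Ah})$ for some~$A$. In Proposition~\ref{prop:polynomial}, the exponent $J$ is independent of~$W$. So the interpolation inequalities on unit balls of $G^\rJ$ show that $U(\fg^\rJ)$ does not increase the order.

\begin{lemma}\label{la:decay}
An $\Omega_2$-closed column $F$ of order $-\infty$ decays.
\end{lemma}
\begin{proof}
Let $\varphi(\tau,t)$ be the $L^2$-norm of $F$ along the Heisenberg fiber, and put $\square=t^2\partial_t^2-t\partial_t+\Delta$. Apply $\square$ to $\varphi^2$ and use~\eqref{eq:laplace}, absorbing the terms with $Y_\pm$ into the one with~$H$. Wherever $\varphi>0$ and $t\ge1$, this gives
\[
 \square\varphi\ge(\mu^2t^2-Ct)\varphi .
\]
On the hyperbolic disc of radius $1$ about $\tau_0$, let $w$ be the square of a bump function, with $0\le w\le1$ and $w(\tau_0)=1$. Then $|\nabla w|^2\ll w$. For $0\le\rho\le\mu$ and $s=\rho-\delta w$, the function $\beta=t^{-J}e^{st}$ satisfies
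\[
 \square\beta/\beta=(s^2+\delta^2|\nabla w|^2)t^2-2sJt+O(t)+O(J^2).
\]
Fix a small $\delta>0$. If $\rho\ge\mu/2$, then $s\ge\mu/4$ and the coefficient of $t^2$ is at most~$\mu^2$. If $\rho\le\mu/2$, then that coefficient is at most~$\mu^2/2$. In both cases $\square\beta\le(\mu^2t^2-Ct)\beta$ for large $J$ and $t\ge t_0(J)$. The same holds with $w=0$.

Suppose that $\varphi=O(t^{-J}e^{\rho t+A_Jh})$ for all~$J$. The maximum principle on the product of the disc and $[t_0,\infty)$ bounds $\varphi$ by $Ce^{Ah(\tau_0)}\beta+\eps t^{-J}e^{\rho t}$ for every $\eps>0$, with $C$ and $A$ independent of $\tau_0$ and~$\eps$. Evaluating at $\tau_0$, we recover the assumption with $\rho-\delta$ in place of~$\rho$. Start at $\rho=\mu$ and repeat until $\rho<0$.
\end{proof}

\subsection{The limit}

\begin{proposition}\label{prop:limit}
Let $F$ be an $\Omega_2$-closed column of finite order $a$. Then
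\[
 \Klim(F):=\lim_{t\to\infty}t^{-a}e^{-\mu t}F(\cdot,t)
\]
exists locally uniformly and is nonzero. It is an eigenfunction of $\Theta:=H/\mu+\frac12(1-\kappa_2)$ with eigenvalue~$a$, and its entries lie in~$\cN^!_m$. The column $N_+F$ has order $a+1$, and $\Klim(N_+F)=-Y_+^2\Klim(F)$. If $F$ is closed, then $D\Klim(F)=0$.
\end{proposition}
\begin{proof}
Write $O^*(t^c)$ for a function all of whose $U(\fg^\rJ)$-derivatives are $O(t^{c+\eps}e^{Ah})$ for every $\eps>0$ and some~$A$. Then $\Psi=e^{-\mu t}F$ is $O^*(t^a)$, and~\eqref{eq:laplace} becomes
\[
 (\partial_t+2\mu-2t^{-1})\,t\partial_t\Psi=2\mu\Theta\Psi+O^*(t^{a-1/2}).
\]
Integrating this first order equation from $t=1$, we obtain $t\partial_t\Psi=O^*(t^a)$. Consequently, $(\partial_t+2\mu)(t\partial_t\Psi-\Theta\Psi)=O^*(t^{a-1/2})$, and a second integration gives
\[
 t\partial_t\Psi=\Theta\Psi+O^*(t^{a-1/2}).
\]
On each Heisenberg fiber, $\Theta$ is self-adjoint, with spectrum in $\frac12\ZZ$ and bounded below. We integrate the spectral components below $a$ from $t=1$, and the others from $t=\infty$. This gives $\Psi=t^a\Psi_0+O(t^{a-\delta}e^{Ah})$ in $L^2$ of the fibers, where $0<\delta<\frac12$ and $\Theta\Psi_0=a\Psi_0$. Interpolation with $\Psi=O^*(t^a)$, applied to differences of $t^{-a}\Psi$ on dyadic intervals, improves the error to~$O^*(t^{a-\delta})$. By the definition of~$a$, we have $\Psi_0\ne0$.

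Equation~\eqref{eq:N} and the bound for $t\partial_t\Psi$ now show that
\[
 N_-F=t^{a+1}e^{\mu t}\big(D\Psi_0+O^*(t^{-\delta})\big),\qquad
 N_+F=t^{a+1}e^{\mu t}\big(-Y_+^2\Psi_0+O^*(t^{-\delta})\big).
\]
By~\eqref{eq:AB}, $\fp^-$ raises the order of an $\Omega_2$-closed column by at most~$1$, and $\fp^+$ raises it by at most~$\frac12$. Hence~\eqref{eq:casimir} yields, possibly with a smaller $\delta$,
\[
 \Omega_4F=t^{a+2}e^{\mu t}\big(-Y_+^2D\Psi_0+O^*(t^{-\delta})\big).
\]
As an eigenfunction of $\Theta$, $\Psi_0$ is annihilated by a power of~$Y_-$. Recall that $Y_+$ is injective on such functions and commutes with~$D$. If $F$ is closed, we conclude that $D\Psi_0=0$. In general, $\Omega_4^iF$ has order $a+2i$ as long as $D^i\Psi_0\ne0$. These columns span a finite dimensional space, so $D^i\Psi_0=0$ for some~$i$. Since $2\mu X_-=D+Y_-^2$, a power of $X_-$ annihilates~$\Psi_0$.
\end{proof}

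\subsection{The inverse Kohnen limit process}

Let $\cN\subset\cN_m^!$ be a submodule with finite dimensional weight spaces. Fix a representation $\pi$ of $K$ with $\pi(-1)=\varrho(-1)$, and a matrix $\lambda$ that commutes with it. Let $E$ be the finite dimensional space of tuples with entries in $\cN$ that transform under $\SO_2(\RR)$ according to~$\pi$. Let $\mathcal S$ be the space of columns $\Phi$ of type $\pi$ with $\Omega_2\Phi=\lambda\Phi$ and $\Phi(\cdot,t)\in E$ for all~$t$.

\begin{lemma}\label{la:inverse}
The elements of $\mathcal S$ have entries in $\cE^!_m$. The decaying ones form a subspace of codimension $\dim E$. Every eigenvector of $\Theta$ in $E$ equals $\Klim(\Phi)$ for some $\Phi\in\mathcal S$.
\end{lemma}
\begin{proof}
By~\eqref{eq:laplace}, $\mathcal S$ is the solution space of an ordinary differential equation
\[
 \partial_t^2\Phi=\mu^2\Phi+O(t^{-1})(\Phi,\partial_t\Phi)
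\]
in~$E$. It is finite dimensional and stable under~$\fz$, which proves the first claim. The second one is the usual exponential dichotomy for such equations. Filter the quotient of $\mathcal S$ by the decaying solutions by order. By Lemma~\ref{la:decay} and Proposition~\ref{prop:limit}, $\Klim$ embeds the graded piece of order $a$ into the $a$-eigenspace of~$\Theta$. Counting dimensions, we see that all these embeddings are onto.
\end{proof}

\begin{proposition}\label{prop:principal}
Every element of $\cW_m$ is the sum of an element of $\cE^!_m$ and a decaying function.
\end{proposition}
\begin{proof}
Let $F$ be a column with $\Omega_2F=\lambda F$. By averaging, we may assume that $\lambda$ commutes with~$\pi$. If $F$ has finite order, apply Lemma~\ref{la:inverse} to the module generated by the entries of $\Klim(F)$. We obtain $\Phi$ with the same limit and hence the same order. Then $F-\Phi$ has smaller order, and the same $\pi$ and~$\lambda$. Finite orders lie in the spectrum of $\Theta$, which is discrete and bounded below. So after finitely many steps, Lemma~\ref{la:decay} applies.
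\end{proof}

\section{Fourier-Jacobi terms of index $m=0$}\label{sec:zero}

In this section, $\chi=\eps t+(J+1)\log t$ and $q=\eps t+J$. We apply Lemma~\ref{la:commutator} to the weight $\chi-\log t$, and rewrite the result in the norm attached to~$\chi$. With $\beta=-t\partial_t+\mu t+2q$, we obtain for any index
\begin{equation}\label{eq:hardy}
 \|tP_-u\|^2\ge4(qtHu,u)+2J\|X_-u\|^2-(\omega\beta u,\beta u),\qquad
 \|\beta u\|^2=\|tbu\|^2-2J\|u\|^2 .
\end{equation}
Twice, here and in Section~\ref{ssec:koecher}, we will deduce from this that
\begin{equation}\label{eq:goal}
 \|tP_-u\|^2\ge cJ\big(\|tbu\|^2+\|t^{1/2}Y_-u\|^2+\|X_-u\|^2+\|u\|^2\big)-C'
\end{equation}
with an absolute constant $c>0$. The next lemma explains how this is used.

\begin{lemma}\label{la:chain}
Let $F$ be a column and $\lambda$ a constant matrix. Suppose that~\eqref{eq:goal} and its analogue for $P_+$ hold for $u=F$, $\fp^+F$, and $N_-F$. If $J$ is large in terms of $\lambda$ and the $K$-types of~$F$, then $\|F\|\le\|(\Omega_4-\lambda)F\|+O(\sqrt{C'})$.
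\end{lemma}
\begin{proof}
We suppress $C'$. By~\eqref{eq:AB} and~\eqref{eq:N}, the hypothesis gives $\|u\|+\|\fp^\pm u\|\ll J^{-1/2}\|N_\pm u\|$. We have $[\fp^+,\fp^-]\subset\fk$ and $[N_-,\fp^+]\subset\fp^-U(\fk)$. Therefore
\begin{align*}
 \|F\|+\|\fp^+\fp^-F\|&\ll J^{-1/2}\big(\|N_-F\|+\|N_-\fp^+F\|\big)\\
 &\ll J^{-1/2}\big(\|N_-F\|+\|\fp^+N_-F\|\big)\ll J^{-1}\|N_+N_-F\| .
\end{align*}
Now use~\eqref{eq:casimir}.
\end{proof}

\begin{proposition}\label{prop:zero}
Every element of $\cW_0$ is $O(t^Ae^{Ah})$ for $t\ge1$ and some $A$.
\end{proposition}
\begin{proof}
The constant term along the Heisenberg group is finite under the center of the enveloping algebra of the Levi factor. So it is annihilated by a nonzero polynomial in $t\partial_t$, and satisfies the bound. It remains to consider a closed column $F$ with mean zero on all Heisenberg fibers.

By Proposition~\ref{prop:rate}, $\rho(F,\sigma)\le0$ for large~$\sigma$. Put $\psi=\sigma h+J\log h$. Then all derivatives of $F$ have finite norm for every $\eps>0$. For large~$J$, we have $\omega\le-J$ outside a compact set $\Sigma\subset\Gamma^\rJ\backslash G^\rJ$, and $\omega\le C_J$ on~$\Sigma$.

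Let $u$ be one of the columns in Lemma~\ref{la:chain}, cut off to $t\ge t_0$. As $\Re(t\partial_tu,u)\ge J\|u\|^2$, we have $\|\beta u\|^2\ge\frac12\|tbu\|^2\ge\frac12J^2\|u\|^2$. Therefore~\eqref{eq:goal} follows from~\eqref{eq:hardy}, provided that the part $\|\beta u\|_\Sigma^2$ of $\|\beta u\|^2$ that lies over $\Sigma$ can be absorbed.

Use~\eqref{eq:agmon} and~\eqref{eq:laplace}, with $w$ multiplied by $t$ and by a cutoff in $\tau$ that is supported on a larger compact set~$\Sigma'$. This gives $\|\beta u\|^2_\Sigma\le C_J\|qu\|^2_{\Sigma'}+C'$. Over $\Sigma'$, the operator $H$ has a uniform spectral gap on functions of mean zero. Hence
\[
 \|\beta u\|^2_\Sigma\le C_J\,(\eps+J/t_0)\,(qtHu,u)+C'.
\]
For small $\eps$ and large $t_0$ this proves~\eqref{eq:goal}, with $C'$ independent of~$\eps$. The case of $P_+$ is the same. By Lemma~\ref{la:chain}, $\|F\|$ remains bounded as $\eps\to0$, which implies the claim.
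\end{proof}

\section{Principal parts of weak Maa\ss-Siegel forms}\label{sec:global}

Let $f\in\cW$. We summarize what Lemma~\ref{la:large-index} and Propositions~\ref{prop:polynomial} and~\ref{prop:zero} say on~$\fS$. There is $M$ such that $f_m$ decays for $|m|>M$, and
\begin{equation}\label{eq:siegel-set}
 \sum_{|m|>M}|f_m|\ll1,\qquad
 f_m\ll t^Ae^{Ay}\cdot\begin{cases}1,&\text{if $f_m$ decays,}\\ e^{2\pi|m|t},&\text{in general.}\end{cases}
\end{equation}
To pass to other points, we use the subgroup $\GL_2(\ZZ)\subset\Gamma$. If $y,t\ge\frac12$, then the Minkowski reduction of $Y$ yields a point of~$\fS$. Its coordinates satisfy
\begin{equation}\label{eq:reduction}
 y_{\mathrm{red}}\ll\sqrt{yt},\qquad t_{\mathrm{red}}\ll y+t .
\end{equation}

\subsection{Kohnen limits have no poles}\label{ssec:poles}

\begin{lemma}\label{la:one-sided}
Let $F$ be a closed column with entries in $\cW$ such that $F_m$ decays for all $m<0$. Let $T$ be indefinite, and let $S$ be a rational symmetric matrix such that $S$ and $S-T$ are positive semi-definite of rank~$1$. Then $|F_T|^2e^{-4\pi\tr SY-\eps\tr Y}$ is integrable at infinity on every closed subcone of $\{Y>0\}$, for all $\eps>0$.
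\end{lemma}
\begin{proof}
After applying an element of $\GL_2(\ZZ)$, we may assume that $S=\diag(s,0)$. Since $T$ is nondegenerate, its bottom-right entry $m'$ is then negative. Put $\sigma_0=2\pi s$.

In every basis of $\ZZ^2$, we have $Y\ge te_{22}$, and hence $\tr SY\ge t\max(T_{22},0)$. We use this in a basis in which $Y$ is reduced. A Fourier term is bounded by the supremum of the Fourier-Jacobi term that contains it. So~\eqref{eq:siegel-set} and~\eqref{eq:reduction} show that
\begin{equation}\label{eq:FT}
 uF_T\ll(y+t)^A\exp\big(\sigma_0y+C\sqrt{yt}\big)\qquad(y,t\ge1)
\end{equation}
for each $u\in U(\fg)$. The element $\begin{psmatrix}0&e_{11}\\0&0\end{psmatrix}\in\fg$ acts on Fourier terms of index $T$, at upper triangular points, by $2\pi iy(n+r\alpha+m'\alpha^2)$. As $m'\ne0$, we may insert a factor $(1+|\alpha|)^{-2}$ on the right of~\eqref{eq:FT}. In the same way, $uF_T\ll(1+|\alpha|)^{-2}$ for $1\le y\le2$ and $t\ge1$, because $F_{m'}$ decays.

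Let $\eta(y)$ be a cutoff that vanishes for $y\le1$ and equals $1$ for $y\ge2$. We have shown that $\eta F_T$ is tame for all $\sigma>\sigma_0$, in the variant where $\Lambda$ consists of translations. By~\eqref{eq:FT}, its rate is at most $C^2/(\sigma-\sigma_0)$. Lemma~\ref{la:convex} shows that $F_T\,e^{-(\sigma_0+\eps)y-\eps t}$ is square integrable over $y\ge2$, $t\ge1$, for all $\eps>0$. This implies the claim.
\end{proof}

\begin{proposition}\label{prop:no-poles}
Let $f\in\cW$ and $m\ne0$. Then $f_m$ is the sum of an element of $\cE_m$ and a decaying function.
\end{proposition}
\begin{proof}
We may assume that $m>0$ and that $f$ is an entry of a closed column~$F$. For the finitely many $m'<0$ for which $F_{m'}$ does not decay, Proposition~\ref{prop:principal} provides columns with entries in~$\cE^!_{m'}$. Their values generate submodules of $\cN^!_{m'}$ whose weights are bounded above. So some power $N_+^i$ annihilates all of them, and $F^+=N_+^iF$ satisfies the hypothesis of Lemma~\ref{la:one-sided}.

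We follow the induction in the proof of Proposition~\ref{prop:principal}. Suppose that a column $\Phi$ with entries in $\cE_m$ has been subtracted, and that $F_m-\Phi$ has finite order. We have to show that $\Psi_0=\Klim(F_m-\Phi)$ has entries in~$\cN_m$. Otherwise, $\Psi_0$ has a nonzero Fourier term of indefinite index~$T$. Then so does $\Klim(F^+_m-N_+^i\Phi)=\pm Y_+^{2i}\Psi_0$, whereas $N_+^i\Phi$ has none. By Proposition~\ref{prop:principal} and~\eqref{eq:jacobi-term}, we have at $\Re Z=0$ and for $y,t\ge2$
\[
 F_T^+=e^{2\pi|n_0|y-2\pi my(\alpha-\alpha_0)^2}\sum_\nu g_\nu(t)\,y^{a_\nu}(\alpha-\alpha_0)^{b_\nu}+O(e^{Ay}).
\]
The sum is finite, the monomials in it are distinct, and $\max_\nu|g_\nu(t)|\gg t^{-A}e^{\mu t}$ for large~$t$.

Set $S=T-\diag(n_0,0)$, so that $\tr SY=mt+my(\alpha-\alpha_0)^2$. Fix $L>A/\mu$ and consider the region
\[
 t/2L\le y\le t/L,\qquad|\alpha-\alpha_0|\le t^{-1/2}.
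\]
It lies in a closed subcone of $\{Y>0\}$, and on it $2\pi\tr SY=\mu t+O(1)$. Rescale $y$ and $\alpha-\alpha_0$ to a fixed rectangle, on which the monomials are linearly independent. We find that for fixed large~$t$, the $L^2$-norm of $F^+_T$ over the region is at least $t^{-C}e^{\mu t+\pi|n_0|t/L}$. This contradicts Lemma~\ref{la:one-sided}.
\end{proof}

\subsection{Forms without principal part}\label{ssec:koecher}

\begin{proposition}\label{prop:koecher}
Let $f\in\cW$. If $f_m$ decays for all $m\ne0$, then $f\in\cA$.
\end{proposition}
\begin{proof}
Let $F$ be a closed column whose entries span the space generated by $f$ under $K$ and~$\fz$. By~\eqref{eq:siegel-set},
\begin{equation}\label{eq:strip}
 uF\ll t^Ae^{Ay}\quad\text{on }\fS
\end{equation}
for each $u\in U(\fg)$. By~\eqref{eq:reduction}, it follows that $uF\ll(t+h)^Ae^{C\sqrt{th}}$ for $t\ge\frac12$. So Lemma~\ref{la:convex} applies to every $F_m$ with $\sigma_0=0$. Given $\sigma>0$, Lemma~\ref{la:large-index} shows that $F_m\ll e^{\sigma h/2-c|m|t}$ uniformly for all but finitely many~$m$. Hence $Fe^{-\eps(t+h)}$ is square integrable over $t\ge1$ for all $\eps>0$. We conclude that $F$ and its derivatives are $O(e^{\eps\hgt})$ for all $\eps>0$.

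Let $\min Y$ be the minimum of $Y$ on nonzero integral vectors. Smooth the characteristic function of $\{\min Y\ge\frac13\}$ by right convolution. This gives a $\GL_2(\ZZ)$-invariant function $\eta(Y)$ with bounded $U(\fg)$-derivatives, which vanishes for $\min Y\le\frac14$ and equals $1$ for $\min Y\ge\frac12$. On its support, $y\ge\frac14$, $yt\gg1$, and $\hgt\ll y+t$.

Let $\Lambda$ be the stabilizer of $\tau=i\infty$ in $\Gamma^\rJ$, and integrate over all $y,t>0$ with
\[
 \psi=\eps y+J\log y,\qquad\chi=\eps t+(J+1)\log t .
\]
All derivatives of $\eta F$ have finite norm. For large $J$ we have $\omega=\kappa_1-2J\le-J$, and so $\|X_-u\|^2\ge J\|u\|^2$. Retaining only $\frac J2\|\beta u\|^2$ in~\eqref{eq:hardy}, we find that
\[
 \|tP_-u\|^2\ge4J(tHu,u)+J\|X_-u\|^2+\tfrac J2\|tbu\|^2 .
\]
Thus~\eqref{eq:goal} holds for every index, with $C'=0$, and likewise for~$P_+$. Let $\Omega_4F=\lambda F$. We apply Lemma~\ref{la:chain} to each $\eta F_m$ and sum over~$m$ to obtain
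\[
 \|\eta F\|\le\|(\Omega_4-\lambda)(\eta F)\|,
\]
where $J$ is independent of~$\eps$. The function on the right is supported where $\frac14\le\min Y\le\frac12$. By~\eqref{eq:strip}, it is $O((y+t)^A)$ there. Hence $\|\eta F\|\ll\eps^{-A}$. Near a point of Siegel's fundamental domain we have $\eta=1$, and the choice $\eps=1/t$ shows that $F\ll t^A$ at that point.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:no-poles} and Lemma~\ref{la:large-index} define a homomorphism $\cW\to\bigoplus_m\cP_m$. By Proposition~\ref{prop:limit} and Lemma~\ref{la:decay}, an element of $\cW_m$ with $m\ne0$ decays as soon as it grows at most polynomially in $t$ for bounded~$h$. So the kernel contains~$\cA$, and it equals $\cA$ by Proposition~\ref{prop:koecher}.

It remains to prove surjectivity. Let $p\in\cE_m$, and let $\mathfrak I\subset\fz$ be an ideal of finite codimension that annihilates~$p$. Let $\eta(t)$ be a cutoff that vanishes for $t\le1$ and equals $1$ for $t\ge2$. Set
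\[
 \widetilde p(g)=\sum_{\gamma\in\pm\Gamma^\rJ\backslash\Gamma}\varrho(\gamma)^{-1}(\eta p)(\gamma g).
\]
The nonzero terms correspond to primitive vectors $x$ with $|xg|\le1$. There are $O(\hgt(g)^2)$ of them, and they satisfy $t(\gamma g)\le\hgt(g)$ and $h(\gamma g)\ll\hgt(g)^2$. By Lemma~\ref{la:nearly}, $\widetilde p=O(e^{A\hgt})$. If $h(g)$ is bounded and $t(g)\ge2$, then $t(\gamma g)$ is bounded for all $\gamma\notin\pm\Gamma^\rJ$, so that $\widetilde p-p=O(t^A)$ there.

Let $\cU$ be the space of $K$-finite functions of type $\varrho$ all of whose $U(\fg)$-derivatives are $O(\hgt^A)$ for a common~$A$. The elements of $\mathfrak I(\eta p)$ are supported in $1\le t\le2$. So Lemma~\ref{la:nearly} shows that $\mathfrak I\widetilde p\subset\cU$.

Franke proved that the $K$-finite functions of uniformly moderate growth on a congruence quotient form an acyclic module for the functor $V\mapsto\bigcup_n\{v\in V:\mathfrak I^nv=0\}$ on $(\fg,K)$-modules (\cite[Theorem~16]{Fra}; see also~\cite[Section~5]{Su}). The kernel of $\varrho$ is a congruence subgroup~\cite{BMS}, so this applies to~$\cU$. Hence the class of $\widetilde p$ modulo $\cU$ contains a function $f$ that is annihilated by a power of~$\mathfrak I$. Then $f\in\cW$, and $f-p=O(t^A)$ for bounded $h$ and $t\ge2$. By the first paragraph, the principal part of $f$ is $p$ in index~$m$ and zero in all other indices.
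\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The restriction of the $K$-type $(k_1,k_2)$ to $\SO_2(\RR)$ contains each weight $k_2\le k\le k_1$ once. By Lemma~\ref{la:nearly}, the sum in~(1) is the dimension of the space $E$ in Lemma~\ref{la:inverse}, for $\cN=\cN_m$. That lemma shows that the multiplicity is at least $\dim E$. Conversely, suppose that $(\Omega_2-\lambda)\Phi$ decays and $\Phi$ does not. Adjoining decaying entries makes $\Phi$ an $\Omega_2$-closed column, so $\Phi$ has a nonzero limit in~$E$. The filtration by order gives the opposite inequality.

In~(2), the function $f_m=(yt)^{k/2}\widetilde\phi_m$ is a closed column on which $\kappa_2=k$. By Proposition~\ref{prop:limit}, its order is $j+1-k/2$ for some $j\ge0$. Its limit $\Psi_0$ satisfies $H\Psi_0=\mu(j+\frac12)\Psi_0$ and $D\Psi_0=0$, and lies in $\cN_m$ by Proposition~\ref{prop:no-poles}. Hence $\Psi_0\in Y_+^j\,\rJ_{k-j,m}$. A function $\phi(\tau,z)$ of weight $k$ corresponds to the function $y^{k/2}\phi(\tau,z)e(m\tau')e^{\mu t}$ on~$G^\rJ$, which gives the stated formula.
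\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:koecher}]
The weight $0$ does not occur in any $\cN_m$, which proves~(1). For trivial~$\varrho$, we have $\rJ_{1,m}=0$ for all $m$ by a theorem of Skoruppa~\cite[Theorem~5.7]{EZ}, while $\rJ_{2,37}\ne0$ by~\cite[\S9]{EZ}. By Lemma~\ref{la:nearly} and Theorem~\ref{thm:limit}, the $K$-type $(k_1,k_2)$ therefore occurs in some $\cP_m$ with $m>0$ if and only if $k_1\ge2$. By conjugation, it occurs for some $m<0$ if and only if $k_2\le-2$. Now~(2) follows from Theorem~\ref{thm:main}.

A skew-harmonic form is annihilated by Maa\ss's covariant matrix-valued Laplace operator~\cite{Maa}. It corresponds to a function $f$ of scalar weight that is an eigenfunction of~$\fz$ (see~\cite{BRR}). On~$G$, the off-diagonal entries of Maa\ss's system read
\[
 (X_+B_-+B_+A_-)f=0,\qquad(B_+X_-+A_+B_-)f=0 .
\]
Indeed, these are their terms of second order, and no term of lower order has the same weight under~$K$. Suppose that $f_m$ has finite order $a$ for some $m>0$. The coefficient of $t^{a+3/2}e^{\mu t}$ in the first equation is $2\mu Y_+\Klim(f_m)$, which is nonzero. This contradiction shows that $f_m$ decays. The second equation settles $m<0$ in the same way, and Proposition~\ref{prop:koecher} gives~(3).
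\end{proof}

\end{document}
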